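\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}[pro]{Lemma}
\newtheorem{theorem}[pro]{Theorem}
\newtheorem{definition}[pro]{Definition}
\newtheorem{corollary}[pro]{Corollary}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fw}{\mathfrak w}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
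\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Split centralizers and locally homogeneous manifolds]
{Split centralizers and closed manifolds locally modelled on reductive homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple Lie group and $H$ a noncompact reductive subgroup.
We prove that no closed manifold is locally modelled on $G/H$ when the centralizer of $H$ has larger real rank than $H$.
The structure need not be complete, and the centralizer may be abelian.
For a fixed simple $H$ and all large $n$, the same conclusion holds for every embedding of $H$ in $\SL(n,\RR)$, $\SL(n,\CC)$ or $\SL(n,\HH)$ whose centralizer has real rank at least two.
When the two ranks are equal, we construct manifolds of finite volume on which the centralizer acts with constant cocycle.
\end{abstract}

\maketitle

\section*{Introduction}

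A manifold $M$ is locally modelled on $G/H$ if there is a local diffeomorphism $\tilde M\to G/H$ which is equivariant under a homomorphism $\pi_1(M)\to G$.
The basic examples are the Clifford--Klein forms $\Gamma\backslash G/H$.
When $G$ is simple and $H$ is reductive and noncompact, compact Clifford--Klein forms are rare, and many obstructions are known.
(See \cite{Ko}, \cite{Ma}, \cite{KT}, \cite{KMT}.)
Most of them rest on the proper action of $\Gamma$.
It is not known in general whether a closed manifold locally modelled on $G/H$ is complete, so these obstructions leave open the following problem (compare \cite[\S1.1]{Co2}):
\emph{for which $G/H$ does there exist a closed manifold locally modelled on $G/H$?}

Two general methods apply without completeness.
One is cohomological and is due to Benoist--Labourie \cite{BL} and Morita \cite{Mo1}, \cite{Mo2}; compare \cite{Th}.
The other was introduced by Zimmer \cite{Zi} and carried over to locally modelled manifolds by Labourie--Mozes--Zimmer \cite{LMZ}.
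The centralizer $Z_G(H)$ acts, up to a covering, on a principal $H$-bundle over $M$, and one applies cocycle superrigidity.
(See \cite{CZ}, \cite{LZ}, \cite{Co1} for further results on Clifford--Klein forms.)
This requires the centralizer to contain a semisimple group for which superrigidity holds.
We shall show that a split torus suffices.

Throughout, $G$ is a connected linear simple Lie group, $H$ is a closed connected noncompact subgroup stable under a Cartan involution, and $\rank$ means real rank.
In \S\ref{s:inj} we prove:

\vskip0.2cm
\noindent{\bf Theorem A.}\
{\em If $\rank Z_G(H)>\rank H$, then no closed manifold is locally modelled on $G/H$.}
\vskip0.2cm

In particular, when $H$ has real rank one, the problem is settled for all centralizers of higher rank.
An example is $\SO_0(p+2,3)/\SO_0(p,1)$.
Theorem A also applies to $\SL(n,\KK)/H$ ($\KK=\RR,\CC,\HH$) whenever $\KK^n$ has at least $\rank H+2$ irreducible summands.
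If the summands are absolutely irreducible and pairwise inequivalent, the centralizer is abelian and superrigidity is not available.
For $\SL(n,\KK)/\SL(m,\KK)$ the condition reads $n\geq 2m$.

For large representations, three summands are enough (\S\ref{s:sl}).

\vskip0.2cm
\noindent{\bf Theorem B.}\
{\em For each noncompact simple Lie algebra $\fh$ there is a number $n_0$ with the following property.
Let $n\geq n_0$ and let $H\subset \SL(n,\KK)$ be any connected subgroup with Lie algebra isomorphic to $\fh$.
If the centralizer of $H$ has real rank at least $2$, then no closed manifold is locally modelled on $\SL(n,\KK)/H$.}
\vskip0.2cm

Both results come from one dynamical statement.
Call a subalgebra of $\fg$ \emph{split} if it is abelian and diagonalizable over $\RR$ in the adjoint representation.
A split subalgebra $\fa$ commuting with $\fh$ acts on $M$ preserving volume.
The growth of its $H$-valued cocycle is recorded by a linear map $\lambda:\fa\to\fh$ with split image, the \emph{Lyapunov map} (\S\ref{s:lyap}).

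\vskip0.2cm
\noindent{\bf Theorem C.}\
{\em Let $M$ be closed and locally modelled on $G/H$. At almost every point the following hold.
\begin{itemize}
\item[(i)] The Lyapunov map $\lambda$ is injective.
\item[(ii)] Let $\dim\fa=2$, and let $T\in\fa$ act on $\fg$ by $\ad(\lambda(T)-T)$.
The weight spaces whose weights are not real multiples of weights of $\fh$ generate a proper subalgebra of $\fg$.
\end{itemize}}
\vskip0.2cm

For (i) we use Ledrappier's invariance principle for zero exponents \cite{Le}, \cite{AV}.
Its combination with accessibility is familiar from partially hyperbolic dynamics \cite{ASV}.
Our flows are not known to be partially hyperbolic, but where the exponents of the cocycle vanish, the stable and unstable leaves belong to smooth foliations.
For (ii) we use noncommuting Lyapunov foliations, in the spirit of Einsiedler--Katok \cite{EK} and of the nonresonance principle of Brown--Rodriguez Hertz--Wang \cite{BRW2}.

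We do not settle the problem for every centralizer with $1\leq\rank Z_G(H)\leq\rank H$.
The next result (\S\ref{s:ex}) shows that an argument based only on a finite invariant volume and Lyapunov exponents cannot relax the inequality of Theorem A in general.

\vskip0.2cm
\noindent{\bf Theorem D.}\
{\em Let $G=\SL(2r+1,\RR)$ and $H=\SL(r+1,\RR)$ with $r\geq1$, so that $\rank Z_G(H)=\rank H=r$.
There is a manifold of finite volume, locally modelled on $G/H$, on which the identity component of $Z_G(H)$ acts with a cocycle independent of the point.}

\section{Action of the centralizer}\label{s:act}

Suppose that $M$ is closed, connected and locally modelled on $G/H$.
Benoist and Labourie \cite{BL} proved that no such $M$ exists if the center of $\fh$ contains a nonzero split subalgebra.
Hence \emph{$H$ has compact center}, and $\fh$ has a noncompact simple ideal $\fs$.

Pull back $G\to G/H$ to $\tilde M$ and divide by $\pi_1(M)$.
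This gives a connected principal $H$-bundle $\pi:\cP\to M$.
Each $X\in\fg$, viewed as a left invariant field, induces a vector field $\hat X$ on $\cP$, and $[\hat X,\hat Y]=\widehat{[X,Y]}$.
We write $pe^X$ for the time one flow of $\hat X$ from $p$ when it exists.
The invariant density of $G/H$ induces a smooth measure $\mu$ on $M$, which we normalize to have mass one.

Fix a split subalgebra $\fa$ commuting with $\fh$.
As $H$ has compact center, $\fa\cap\fh=0$.
For $T\in\fa$ the field $\hat T$ is $H$-invariant, so it is complete by compactness of $M$.
Thus $\fa$ acts on $\cP$, commuting with $H$.
The induced action $x\mapsto xe^T$ on $M$ preserves $\mu$, because $\ad T$ is traceless on $\fg/\fh$.

Choose a Borel section $s:M\to\cP$ with relatively compact image, and define $\eta:\cP\to H$ by $p=s(\pi(p))\eta(p)$.
Then
\[
c(x,T)=\eta(s(x)e^T)
\]
is a cocycle: $c(x,T+T')=c(xe^T,T')c(x,T)$.
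It is bounded for $|T|\leq1$, where $|\cdot|$ is a fixed Euclidean norm on $\fg$.
Another choice of $s$ multiplies $\eta$ on the left by a bounded function.

The actions of $h\in H$ and of $T\in\fa$ carry $\hat X$ to the fields of $\Ad(h^{-1})X$ and $e^{-\ad T}X$ respectively.
So for $p$ over $x$ and $X\in\fg$,
\begin{equation}\label{e:move}
pe^Xe^T=s(xe^T)\,e^{X_T}\,\eta(pe^T),\qquad
X_T=\Ad(\eta(pe^T))\,e^{-\ad T}X,
\end{equation}
and either side is defined if the other is.

For $0\neq T\in\fa$, let $\fn^+(T)$ and $\fn^-(T)$ be the sums of the positive and of the negative eigenspaces of $\ad T$.
They are $\Ad(H)$-invariant subalgebras which meet $\fh$ trivially.

\begin{lemma}\label{l:const}
Let $u\in L^\infty(\cP)$.
Suppose that for each $X\in\fn^+(T)\cup\fn^-(T)$ we have $u(pe^X)=u(p)$ for almost every $p$ at which $pe^X$ is defined.
Then $u$ is constant almost everywhere.
\end{lemma}

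\begin{proof}
The elements $X$ with $\hat Xu=0$ in the sense of distributions form a subalgebra containing $\fn^\pm(T)$.
The subalgebra generated by $\fn^\pm(T)$ is nonzero and is normalized by $\ker\ad T$.
It is therefore an ideal, and equals $\fg$.
\end{proof}

\section{Lyapunov map}\label{s:lyap}

\begin{definition}
A point $p\in\cP$ is {\em regular} if there is a linear map $D:\fa\to{\rm End}(\fg)$, whose values commute and are diagonalizable over $\RR$, such that
\begin{equation}\label{e:reg}
\Ad(\eta(pe^T))=R_Te^{D(T)},\qquad \log\|R_T^{\pm1}\|=o(|T|)\quad(|T|\to\infty).
\end{equation}
\end{definition}

The map $D$ is unique and independent of $s$, because the growth rates of vectors in the directions $T$ and $-T$ determine $D(T)$.
Regularity depends only on $\pi(p)$ and is invariant under $\fa$.
The multiplicative ergodic theorem for abelian actions (see \cite{BRW1}) states that almost every point is regular and that $D$ is measurable.
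One applies it to a lattice of $\fa$ and uses that $c$ is bounded for bounded $T$.

\begin{lemma}\label{l:lyap}
At a regular point $p$ we have $D(T)=\ad\lambda_p(T)$ for a linear map $\lambda_p:\fa\to\fh$ with split image. Moreover
\begin{equation}\label{e:equiv}
\lambda_{ph}=\Ad(h^{-1})\lambda_p,\qquad \lambda_{pe^T}=\lambda_p.
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be a tensor on $\fg$ fixed by $\Ad(H)$.
By \eqref{e:reg}, $e^{D(T)}v=R_T^{-1}v$ grows subexponentially in every direction, so $D(T)v=0$.
Since $H$ has compact center, $\Ad(H)$ is the identity component of a reductive real algebraic group.
Such a group is the stabilizer of its invariant tensors \cite[Proposition 3.1]{De}.
Hence $D(T)\in\ad\fh$.
The formulas \eqref{e:equiv} follow from the uniqueness of $D$.
\end{proof}

We call $\lambda_p$ the \emph{Lyapunov map}.
For $x=\pi(p)$, let $\ell_x(T)$ be the spectral radius of $\ad\lambda_p(T)$.
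This is a seminorm on $\fa$ whose kernel is $\ker\lambda_p$.
It is constant along orbits of $\fa$, and $\ell_x(T)\leq C_0|T|$ with $C_0$ independent of $x$.

\section{Injectivity of the Lyapunov map}\label{s:inj}

\subsection{Ergodicity}
For $T\neq0$, let $\gamma(T)$ be the least absolute value of a nonzero eigenvalue of $\ad T$.

\begin{lemma}\label{l:erg}
If $E=\{x:\ell_x(T)<\gamma(T)\}$ has positive measure, then $f(x)=xe^T$ is ergodic.
\end{lemma}

\begin{proof}
We use Hopf's argument.
Let $\varphi$ be a bounded $f$-invariant function vanishing outside $E$.
If $p$ lies over $x\in E$ and $X\in\fn^+(T)$, then $X_{nT}\to0$ in \eqref{e:move}.
So the forward orbits of $x$ and $y=\pi(pe^X)$ are asymptotic, and the forward Birkhoff averages of a continuous function agree at $x$ and $y$.

On a conull set $M_0$, the function $\varphi$ is a pointwise limit of such averages.
Hence $\varphi(x)=\varphi(y)$ when $x,y\in M_0$ and one of them lies in $E$.
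If neither lies in $E$, both values are zero.
The same holds for $\fn^-(T)$, with $f^{-1}$ in place of $f$.
The local diffeomorphisms $p\mapsto pe^X$ preserve null sets, so $\varphi\circ\pi$ is constant by Lemma \ref{l:const}.
Taking $\varphi=1_E$ shows that $E$ is conull, and the lemma follows.
\end{proof}

\begin{corollary}\label{c:zero}
If the Lyapunov map fails to be injective on a set of positive measure, there is a fixed $T\neq0$ such that $\lambda_p(T)=0$ almost everywhere.
\end{corollary}

\begin{proof}
Choose a unit vector $\tau(x)\in\ker\ell_x$ as a Borel function of the subspace $\ker\ell_x$, and put $\tau(x)=0$ where this subspace is zero.
Then $\tau$ is $\fa$-invariant.
Let $T$ be a unit vector in its essential range.
On a set of positive measure,
\[
\ell_x(T)\leq C_0|T-\tau(x)|<\gamma(T).
\]
By Lemma \ref{l:erg}, $\tau$ is constant almost everywhere, so $\tau=T$.
\end{proof}

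\subsection{Adapted sections}
The following is a form of the construction of Ledrappier and Strelcyn \cite{LS}.
Fix a Riemannian distance $d$ on $M$, and let $\fn=\fn^+(T)$.

\begin{lemma}\label{l:sec}
There is a compact set $\mathcal C\subset\cP$ with the following property.
For every $\varepsilon>0$ there exist a Borel section $s:M\to\mathcal C$, a Borel map $\kappa$ from $M$ to a Euclidean space, a finite union $\Sigma\subset M$ of smooth hyperspheres, and $b>0$ such that:
\begin{itemize}
\item[(a)] If $X\in\fn$ and $|X|\leq b\,d(x,\Sigma)$, then $s(x)e^X=s(y)$ for some $y$ with $\kappa(y)=\kappa(x)$.
\item[(b)] If $\kappa(y)=\kappa(x)$, then $s(y)=s(x)e^X$ for some $X\in\fn$ with $|X|<\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\fw$ be a linear complement to $\fh\oplus\fn$ in $\fg$.
For $p_0\in\cP$, the points $p_0e^We^X$ with $W\in\fw$ and $X\in\fn$ small form the graph of a smooth local section $\sigma$.
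As $\fn$ is a subalgebra, the fields $\hat Y$ ($Y\in\fn$) are tangent to this graph and annihilate the coordinate $W$.
Two points of the graph with the same $W$ differ by some $e^Y$ with $Y\in\fn$, and $Y$ is small when they are close.

Fix finitely many such sections $\sigma_i$, with coordinates $W_i$, and open sets $U_i$ which are relatively compact in their domains and cover $M$.
Put $\mathcal C=\bigcup\sigma_i(\bar U_i)$.
Cover $M$ by small balls $B_1,\dots,B_N$ with $B_j\subset U_{i(j)}$.
If $B_j$ is the first ball containing $x$, put
\[
s(x)=\sigma_{i(j)}(x),\qquad \kappa(x)=(j,W_{i(j)}(x)).
\]
Let $\Sigma=\bigcup\partial B_j$.
Then (b) holds when the balls are small enough.
For small $b$ and $X\neq0$ as in (a), the path $\pi(s(x)e^{tX})$ $(0\leq t\leq1)$ does not reach $\Sigma$, which gives (a).
\end{proof}

\subsection{Invariant measures on the projective bundle}
Recall Ledrappier's theorem \cite{Le}; see also \cite[Theorem A]{AV}.

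\begin{theorem}\label{t:led}
Let $f$ be an invertible measure preserving transformation of a standard probability space.
Let $C$ be a measurable map to $\GL(V)$ with $\log\|C^{\pm1}\|$ integrable, all of whose Lyapunov exponents vanish.
Let $\cB$ be a $\sigma$-algebra such that $f^{-1}\cB\subset\cB$, the map $C$ is $\cB$-measurable, and the $f^n\cB$ generate all measurable sets mod $0$.
Then every measurable family $m_x$ of probability measures on $\PP(V)$ with $m_{f(x)}=C(x)_*m_x$ is $\cB$-measurable mod $0$.
\end{theorem}

\begin{theorem}\label{t:inj}
The Lyapunov map is injective almost everywhere.
\end{theorem}

\begin{proof}
Suppose not. Take $T$ from Corollary \ref{c:zero}, and put $f(x)=xe^T$ and $c(x)=c(x,T)$.
The group $H$ acts on $\PP(\fs)$ through $\Ad$.
The probability measures on $M\times\PP(\fs)$ which project to $\mu$ form a weak-$*$ compact convex subset of $L^1(\mu,C(\PP(\fs)))^*$.
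The skew product defined by $c$ acts continuously on this set, so it has a fixed point.
As $f$ is invertible, the disintegration of a fixed point satisfies $m_{f(x)}=c(x)_*m_x$.
Put $m(s(x)h)=h^{-1}_*m_x$. Then
\begin{equation}\label{e:m}
m(ph)=h^{-1}_*m(p),\qquad m(pe^T)=m(p)
\end{equation}
over a conull subset of $M$.

We claim that, for $X\in\fn^+(T)$,
\begin{equation}\label{e:claim}
m(pe^X)=m(p)\quad\text{for almost every }p.
\end{equation}
Since \eqref{e:m} does not involve the section, we may now take $s$ from Lemma \ref{l:sec} and redefine $\eta$, $c$ and $m_x=m(s(x))$ accordingly.
Choose $\varepsilon_0$ so that $Y\mapsto qe^Y$ is defined and injective on $|Y|<\varepsilon_0$ for all $q\in\mathcal C$.
Let $L\geq1$ bound the norm of $\Ad(c(x))e^{-\ad T}$; such a bound depends only on $\mathcal C$ and $T$.
We take $\varepsilon=\varepsilon_0/L$.
Let $\cB$ be generated by the maps $\kappa\circ f^n$ and $c\circ f^n$ for $n\geq0$.

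First we check that the $f^n\cB$ generate.
Let $x,y$ be regular points with $\lambda(T)=0$ at which $\kappa\circ f^n$ and $c\circ f^n$ agree for all $n\in\ZZ$.
By (b), $s(f^ny)=s(f^nx)e^{Y_n}$ with $Y_n\in\fn^+(T)$ and $|Y_n|<\varepsilon$.
By \eqref{e:move} and the choice of $\varepsilon$, we have $Y_{n+1}=\Ad(c(f^nx))e^{-\ad T}Y_n$. Hence
\[
Y_0=\Ad(c(x,-nT))^{-1}e^{-n\ad T}Y_{-n}.
\]
The first factor grows subexponentially, while the second contracts $\fn^+(T)$ exponentially.
So $Y_0=0$ and $x=y$.
A countable family of Borel maps separating the points of a conull set generates the Borel $\sigma$-algebra mod $0$.

By Theorem \ref{t:led}, there is a conull $f$-invariant set $M_0$ on which $m_x$ is a function of the sequence $(\kappa(f^nx),c(f^nx))_{n\geq0}$.
We may assume that \eqref{e:m} holds and $\lambda(T)=0$ over $M_0$.
Since $\mu\{x:d(x,\Sigma)<\rho\}=O(\rho)$, the Borel--Cantelli lemma lets us assume also that each $x\in M_0$ satisfies $d(f^nx,\Sigma)\geq n^{-2}$ for large $n$.

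Now let $p$ and $p'=pe^X$ lie over $x,y\in M_0$, and put $h_n=\eta(pe^{nT})$.
The vectors $X_{nT}$ in \eqref{e:move} tend to zero exponentially.
By (a), for all large $n$,
\[
p'e^{nT}=s(f^ny)h_n,\qquad \kappa(f^ny)=\kappa(f^nx).
\]
It follows that $c(f^ny)=h_{n+1}h_n^{-1}=c(f^nx)$ for all large $n$.
Therefore $m_{f^ny}=m_{f^nx}$ for large $n$, and \eqref{e:m} gives
\[
m(p')=(h_n^{-1})_*m_{f^ny}=(h_n^{-1})_*m_{f^nx}=m(p).
\]
This proves \eqref{e:claim}.
Replacing $T$ by $-T$ and keeping $m$, we obtain \eqref{e:claim} for $X\in\fn^-(T)$ as well.

Apply Lemma \ref{l:const} to $p\mapsto\int\varphi\,dm(p)$ for a countable dense set of $\varphi\in C(\PP(\fs))$.
We find that $m$ is almost everywhere equal to a single measure $m_0$, which is $H$-invariant by \eqref{e:m}.
For a nilpotent $Y\in\fs$, every orbit of $e^{t\ad Y}$ in $\PP(\fs)$ converges to $\PP(\ker\ad Y)$.
By Poincar\'e recurrence, $m_0$ is supported there.
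The nilpotent elements generate $\fs$ and $\fs$ has no center, so the support of $m_0$ is empty.
This is a contradiction.
\end{proof}

This is Theorem C (i).

\begin{proof}[Proof of Theorem A]
Suppose that $M$ exists, and take $\fa$ of dimension $\rank Z_G(H)$.
By Lemma \ref{l:lyap} and Theorem \ref{t:inj}, $\fh$ contains a split subalgebra of the same dimension.
Hence $\rank Z_G(H)\leq\rank H$.
\end{proof}

\section{Actions of rank two}\label{s:two}

In this section $\dim\fa=2$. For regular $p$ put
\[
\theta_p(T)=\lambda_p(T)-T,
\]
and let $\fg=\bigoplus_{\chi\in\fa^*}\fg_\chi(p)$ be the weight decomposition of $\ad\theta_p$.
For $0\neq X\in\fg_\chi(p)$, the vector in \eqref{e:move} satisfies
\begin{equation}\label{e:rate}
\log|X_T|=\chi(T)+o(|T|).
\end{equation}
The set of weights depends only on $\pi(p)$, and it is symmetric under $\chi\mapsto-\chi$.
It spans $\fa^*$ because $\fa\cap\fh=0$.
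So the kernels of the nonzero weights cut $\fa$ into $2k$ chambers, with $k\geq2$.

Fix vectors $T_1,\dots,T_{2k}$, in cyclic order, from a countable dense subset of $\fa$.
Let $E\subset M$ be the set of regular points at which there are $2k$ chambers, each containing one $T_i$.
Countably many such sets cover the regular set, so it suffices to work on $E$.

Over $E$, the nonzero weights lie on $2k$ rays.
We number them by $l\in\ZZ/2k$, so that the $l$-th ray is negative on $T_l,\dots,T_{l+k-1}$.
By an \emph{interval} we mean a nonempty set $I$ of at most $k$ consecutive indices.
Let $\fu_I(p)$ be the sum of the $\fg_\chi(p)$ with $\chi$ on the rays of $I$.
It is a nilpotent subalgebra, and we put $U_I(p)=\exp\fu_I(p)$.
If $I'$ is obtained by deleting an end of $I$, then $\fu_{I'}(p)$ is an ideal of $\fu_I(p)$.

\subsection{Variation of the Lyapunov map}

\begin{lemma}\label{l:var}
Let $p$ lie over $E$.
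Then $pu$ is defined for all $u\in U_I(p)$, and $(pu)u'=p(uu')$.
If $p'=pu$ is regular, then
\begin{equation}\label{e:var}
\lambda_{p'}(T)-\lambda_p(T)\in\fh\cap\fu_I(p)\qquad(T\in\fa).
\end{equation}
In that case $p'$ lies over $E$, and $\fu_{I'}(p')=\fu_{I'}(p)$ whenever $I'$ is obtained by deleting an end of $I$.
\end{lemma}

\begin{proof}
Let $\Omega\subset\fa$ be the nonempty open cone on which the rays of $I$ are negative, and let $T\in\Omega$.
For $X\in\fu_I(p)$ we have $X_{tT}\to0$ as $t\to+\infty$, by \eqref{e:rate}.
So \eqref{e:move} reduces the first two assertions to the case of small $u$ and $u'$, where they are clear.

It also shows that $\eta(p'e^{tT})\eta(pe^{tT})^{-1}$ stays bounded.
By \eqref{e:reg}, every vector of $\fg$ then has the same growth rate under $e^{t\ad\lambda_p(T)}$ and $e^{t\ad\lambda_{p'}(T)}$.
Thus, for each $a\in\RR$, the two operators have the same sum $F_a$ of eigenspaces with eigenvalue at most $a$.
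Put $\delta=\lambda_{p'}-\lambda_p$.
Then $\ad\delta(T)$ maps $F_a$ into $\sum_{b<a}F_b$.
This means that $\delta(T)$ lies in the sum of the negative eigenspaces of $\ad\lambda_p(T)$ on $\fh$.

On $\fh$ we have $\ad\lambda_p=\ad\theta_p$.
So the component $\delta_\chi(T)\in\fg_\chi(p)$ vanishes whenever $T\in\Omega$ and $\chi(T)\geq0$.
If $\chi=0$, this condition holds on all of $\Omega$.
If $\chi$ lies on a ray not in $I$, it is outside the convex cone spanned by the rays of $I$, and the condition holds on a nonempty open subset of $\Omega$.
In both cases $\delta_\chi=0$ by linearity, which proves \eqref{e:var}.

In a weight basis ordered by the values $\chi(T)$ for some $T\in\Omega$, the algebra $\ad\fu_I(p)$ is strictly triangular.
By \eqref{e:var}, $\ad\theta_{p'}$ therefore has the same weights and multiplicities as $\ad\theta_p$, both on $\fg$ and on the invariant subspace $\fu_{I'}(p)$.
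The last assertions follow.
\end{proof}

\subsection{Absolute continuity}
Say that a Borel set $N\subset M$ is \emph{$I$-null at} $x\in E$ if $\pi(pu)\notin N$ for almost every $u\in U_I(p)$.
This does not depend on the choice of $p$ over $x$.

We use the absolute continuity theorem of Pesin theory \cite{LS}, \cite{PS}, \cite{BP} in the following form.
For a $C^2$ diffeomorphism of a closed manifold preserving a smooth volume, the conditional measures on stable manifolds are equivalent to their Riemannian measures.
Zero exponents are allowed.

\begin{lemma}\label{l:ac}
For every interval $I$ and every Borel set $N\subset M$:
\begin{itemize}
\item[(1)] If $\mu(N)=0$, then $N$ is $I$-null at almost every point of $E$.
\item[(2)] If $N\subset E$ is $I$-null at almost every point of $E$, then $\mu(N)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
First let $|I|=k$, so that $I$ consists of all the rays negative on some $T_i$.
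Put $f(x)=xe^{T_i}$.
The map $u\mapsto\pi(pu)$ has constant rank $\dim\fu_I-\dim(\fu_I\cap\fh)$.
By \eqref{e:move} and \eqref{e:rate}, this is the number of negative Lyapunov exponents of $f$ at $x=\pi(p)$.
The image of a compact set is contracted by $f^n$ at a uniform exponential rate, so it is eventually carried into the local stable manifold of $f^nx$.
Hence our map is a submersion onto an open neighborhood of $x$ in its stable manifold.

Now (1) follows from absolute continuity.
Under the hypothesis of (2), almost every point of almost every stable manifold through $E$ either lies outside $E$ or has a neighborhood, in that manifold, in which $N$ is null.
So $N$ is null in almost every stable manifold, and $\mu(N)=0$.

Next suppose the lemma holds for $I$, and delete an end of $I$ to get $I'$.
Let $B$ be the Borel set of points of $E$ at which $N$ is not $I'$-null, and let $N_0$ be the null set of irregular points.
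By Lemma \ref{l:var}, $U_{I'}(pu)=U_{I'}(p)$ whenever $u\in U_I(p)$ and $pu$ is regular.
Apply Fubini's theorem to $(u,u')\mapsto\pi(puu')$ on $U_I(p)\times U_{I'}(p)$.
At every point where $N_0$ is $I$-null, and hence almost everywhere on $E$, it shows that
\[
N\text{ is $I$-null}\iff B\text{ is $I$-null}.
\]
Together with (1) and (2) for $I$, this gives (1) and (2) for $I'$.
\end{proof}

\begin{proof}[Proof of Theorem C (ii)]
Put $E_0=E$.
Let $E_{j+1}$ be the set of points of $E_j$ at which $N_0\cup(E\setminus E_j)$ is $\{l\}$-null for every $l$.
By Lemma \ref{l:ac}, $E_\infty=\bigcap E_j$ is conull in $E$.
By Lemma \ref{l:var}, if $p$ lies over $E_\infty$, then so does $pu$ for almost every $u\in U_{\{l\}}(p)$.

Fix $p$ over $E_\infty$ with $\lambda_p$ injective.
Call $l$ \emph{nonresonant} if $\fu_{\{l\}}(p)\cap\fh=0$.
A weight which is not a multiple of a weight of $\fh$ lies on a nonresonant ray.
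If $l$ is nonresonant, $u\in U_{\{l\}}(p)$ and $pu$ is regular, then \eqref{e:var} gives $\lambda_{pu}=\lambda_p$.
In particular the weight spaces at $pu$ are those at $p$.
By induction, for any nonresonant $l_1,\dots,l_j$,
\[
\lambda_{pu_1\cdots u_j}=\lambda_p\quad\text{for almost every }(u_1,\dots,u_j)\in U_{\{l_1\}}(p)\times\dots\times U_{\{l_j\}}(p).
\]

Suppose that the nonresonant $\fu_{\{l\}}(p)$ generate $\fg$.
For a suitable sequence $l_1,\dots,l_j$, the product map to $G$ is a submersion at some point.
By analyticity it is a submersion at points arbitrarily close to $(1,\dots,1)$.
Hence $\lambda_q=\lambda_p$ for almost every $q$ in a nonempty open subset of $\cP$.
By \eqref{e:equiv}, $\lambda_p(\fa)$ is then central in $\fh$.
It is split and $H$ has compact center, so $\lambda_p=0$.
This contradicts the choice of $p$.
\end{proof}

\section{Subgroups of $\SL(n,\KK)$}\label{s:sl}

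The real rank of the centralizer of $H$ in $\SL(n,\KK)$ is one less than the number of irreducible summands of $\KK^n$.
We need the following fact on weights.

\begin{lemma}\label{l:grid}
Let $\fh$ be a simple real Lie algebra and $N$ a positive integer.
There is a number $d_0$ with the following property.
For every $2$-dimensional split subalgebra $\mathfrak b\subset\fh$ and every irreducible complex representation of dimension at least $d_0$, the weights of $\mathfrak b$ are not contained in a union of $N$ affine lines.
\end{lemma}

\begin{proof}
Choose a Cartan subalgebra of $\fh_\CC$ containing $\mathfrak b$.
The algebra $\fh_\CC$ has one or two simple ideals.
If the dimension is large, the highest weight $\nu$ for one of them, say $\fh_1$, has large norm.
The weights for $\fh_1$ are the points congruent to $\nu$ modulo the root lattice which lie in the convex hull of the Weyl orbit of $\nu$.
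As the Weyl group is irreducible, this hull contains a ball about $0$ of radius $c|\nu|$, where $c>0$ depends only on $\fh$.

The projection $\fh\to\fh_1$ is injective.
So there are roots $\beta,\beta'$ of $\fh_1$ whose restrictions to $\mathfrak b$ are independent.
Once $|\nu|$ exceeds a bound depending only on $\fh$ and $N$, the weights include a grid
\[
\{\nu_0+i\beta+j\beta':0\leq i,j\leq N\}.
\]
Its restriction to $\mathfrak b$ has $(N+1)^2$ points, and a line contains at most $N+1$ of them.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $M$ exists.
Decompose $\KK^n=V_1\oplus\dots\oplus V_q$ into irreducible summands, with $V_1$ of largest dimension.
By hypothesis $q\geq3$, and by Theorem A we have $q\leq\rank H+1$.
Hence $\dim_\KK V_1\geq n/(\rank H+1)$.

Let $\fa$ consist of the traceless maps which are real scalars on each of $V_1$, $V_2$ and $V_3\oplus\dots\oplus V_q$.
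Take $\lambda$ satisfying (i) and (ii) of Theorem C.
In a suitable basis of $\KK^n$,
\[
\lambda(T)-T=\diag(\chi_1(T),\dots,\chi_n(T)),\qquad \chi_i\in\fa^*.
\]
The multiples of the weights of $\fh$ form a union $\mathcal L$ of at most $R$ lines through $0$, where $R$ is the number of roots of $\fh_\CC$.

Join $i$ and $j$ by an edge when $\chi_i-\chi_j\notin\mathcal L$.
If this graph were connected, the spaces $\KK E_{ij}$ and $\KK E_{ji}$ of its edges would generate $\mathfrak{sl}(n,\KK)$, contrary to (ii).
So we may choose $i$ and $j$ in different components.
No vertex is joined to both.
Thus all of $\chi_1,\dots,\chi_n$ lie in $(\chi_i+\mathcal L)\cup(\chi_j+\mathcal L)$, which is a union of at most $2R$ lines.

The algebra $\fa$ acts on $V_1$ by scalars and $\lambda$ is injective.
So the weights of $\mathfrak b=\lambda(\fa)$ on $V_1$ also lie on $2R$ lines.
On the other hand, $V_1\otimes_\RR\CC$ has an irreducible constituent of dimension at least $\frac12\dim_\KK V_1$.
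This contradicts Lemma \ref{l:grid} with $N=2R$ as soon as $n\geq 2d_0(\rank H+1)$.
\end{proof}

\section{Examples of finite volume}\label{s:ex}

\begin{proof}[Proof of Theorem D]
Write $\RR^{2r+1}=V_1\oplus V_2\oplus V_3=\RR^r\oplus\RR\oplus\RR^r$, and put $W=\{v:v_1+v_3=0\}$.
After conjugation, $H$ is the subgroup which fixes $V_3$ pointwise and preserves $W$.
The identity component of its centralizer consists of the maps $z(g)$, $g\in\GL^+(r,\RR)$, which act by $g$ on $V_3$ and by the scalar $(\det g)^{-1/(r+1)}$ on $W$.

Let $P$ be the identity component of the stabilizer of the flag $V_1\subset V_1\oplus V_2$.
An element of $P\cap H$ fixes $V_3$ pointwise and preserves the map $v\mapsto v_1+v_3$.
Being block triangular of determinant one, it is the identity.
Moreover $\dim P=3r^2+2r=\dim G/H$.
So $P$ embeds as an open subset of $G/H$, and the invariant volume restricts to a left Haar measure.

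Denote the diagonal blocks of an element of $P$ by $g_1,g_2,g_3$.
Its determinant on the nilradical is $(\det g_1/\det g_3)^{r+1}$.
Put
\[
S=\{\det g_1=\det g_3\}\subset P,\qquad Y=\diag(I_r,0,-I_r),
\]
so that $P=S\exp(\RR Y)$.

The group $S$ has a lattice.
Indeed, take a Hermitian form of dimension $2r+1$ and Witt index $r$ for the extension $\QQ(\sqrt2)/\QQ$.
Its special unitary group is a $\QQ$-form of $\SL(2r+1,\RR)$.
The stabilizer of a maximal isotropic subspace is a maximal $\QQ$-parabolic subgroup, and the identity component of its real points is conjugate to $P$.
Its group of rational characters has rank one and contains the determinant on the nilradical.
Hence $S$ is the identity component of the real points of a connected $\QQ$-group without nontrivial rational characters.
By Borel and Harish-Chandra \cite{BHC}, it contains a lattice $\Gamma$.

Now put
\[
M=\Gamma\backslash\{q\exp(tY):q\in S,\ 0<t<1\}.
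\]
This manifold is locally modelled on $G/H$ and has finite volume.
The element $d(g)=\diag(g,(\det g)^{-2},g)$ lies in $S$ and commutes with $Y$.
It preserves $W$ and agrees with $z(g)$ on $V_3$, so $d(g)^{-1}z(g)\in H$.
Therefore $z(g)$ acts on $P\subset G/H$ as right multiplication by $d(g)$, and this action descends to $M$.
With respect to the section given by $P\subset G$, the cocycle is $d(g)^{-1}z(g)$ at every point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASV} A. Avila, J. Santamaria and M. Viana, \emph{Holonomy invariance: rough regularity and applications to Lyapunov exponents}, Ast\'erisque 358 (2013), 13--74.

\bibitem{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010), 115--178.

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

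\bibitem{BL} Y. Benoist and F. Labourie, \emph{Sur les espaces homog\`enes mod\`eles de vari\'et\'es compactes}, Publ. Math. IH\'ES 76 (1992), 99--109.

\bibitem{BHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.

\bibitem{BRW1} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Smooth ergodic theory of $\ZZ^d$-actions}, J. Mod. Dyn. 19 (2023), 455--540.

\bibitem{BRW2} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022), 941--981.

\bibitem{Co1} D. Constantine, \emph{Compact forms of homogeneous spaces and higher-rank semisimple group actions}, arXiv:1209.3940.

\bibitem{Co2} D. Constantine, \emph{Compact Clifford--Klein forms: geometry, topology and dynamics}, arXiv:1307.2183.

\bibitem{CZ} K. Corlette and R. J. Zimmer, \emph{Superrigidity for cocycles and hyperbolic geometry}, Internat. J. Math. 5 (1994), 273--290.

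\bibitem{De} P. Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. 900, Springer, 1982, 9--100.

\bibitem{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003), 1184--1221.

\bibitem{KMT} F. Kassel, Y. Morita and N. Tholozan, \emph{Compact quotients of homogeneous spaces and homotopy theory of sphere bundles}, arXiv:2601.05857.

\bibitem{KT} F. Kassel and N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.

\bibitem{Ko} T. Kobayashi, \emph{Proper action on a homogeneous space of reductive type}, Math. Ann. 285 (1989), 249--263.

\bibitem{LMZ} F. Labourie, S. Mozes and R. J. Zimmer, \emph{On manifolds locally modelled on non-Riemannian homogeneous spaces}, Geom. Funct. Anal. 5 (1995), 955--965.

\bibitem{LZ} F. Labourie and R. J. Zimmer, \emph{On the non-existence of cocompact lattices for $\SL(n)/\SL(m)$}, Math. Res. Lett. 2 (1995), 75--77.

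\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{LS} F. Ledrappier and J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems 2 (1982), 203--219.

\bibitem{Ma} G. Margulis, \emph{Existence of compact quotients of homogeneous spaces, measurably proper actions, and decay of matrix coefficients}, Bull. Soc. Math. France 125 (1997), 447--456.

\bibitem{Mo1} Y. Morita, \emph{Homogeneous spaces of nonreductive type locally modelling no compact manifold}, arXiv:1508.04862.

\bibitem{Mo2} Y. Morita, \emph{Semisimple symmetric spaces that do not model any compact manifold}, arXiv:1811.01495.

\bibitem{PS} C. Pugh and M. Shub, \emph{Ergodic attractors}, Trans. Amer. Math. Soc. 312 (1989), 1--54.

\bibitem{Th} N. Tholozan, \emph{Volume and non-existence of compact Clifford--Klein forms}, arXiv:1511.09448.

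\bibitem{Zi} R. J. Zimmer, \emph{Discrete groups and non-Riemannian homogeneous spaces}, J. Amer. Math. Soc. 7 (1994), 159--168.

\end{thebibliography}

\end{document}
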